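\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=3cm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{redthm}[thm]{Reduction Theorem}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{NB}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\Scal}{\operatorname{Scal}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\hook}{\mathbin{\lrcorner}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{Solvmanifolds at infinity of Ricci-flat and $G_2$ manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
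\subjclass[2020]{Primary 53C25; Secondary 53C29, 53C23, 53C30}

\begin{abstract}
We determine the geometry at infinity of a Ricci-flat manifold, of any dimension, whose curvature decays quadratically and whose asymptotic cone is a half-line. The end is the product of an infranilmanifold with a half-line, and balls have volume $R^{1+\kappa+o(1)}$. Either $\kappa=1$ and the end is modelled on Kasner metrics, or $\kappa$ is the supremum of $\Scal^2/|\Ric|^2$ over the left-invariant metrics of the nilpotent group. In the second case the end has a unique model, which is conformal to a solvmanifold and is determined by the fundamental group of the end. A parallel spinor rules out the first case. For $G_2$ manifolds the models are exactly the flat cylinder and the six solvmanifolds studied by Agricola, Chiossi and Fino, so the order of volume growth is $1$, $4/3$, $3/2$, $8/5$ or $5/3$.
\end{abstract}

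\maketitle

\section{Introduction}\noindent
Non-compact Ricci-flat manifolds are usually organised by their behaviour at infinity. For holonomy $G_2$ the conical ends of Bryant and Salamon \cite{BrS} came first, and there is now a detailed theory of locally conical ends as well \cite{FHN}. Much less is known about ends that look one-dimensional from afar without being cylinders.

Candidates for such ends come from supergravity. Gibbons, L\"u, Pope and Stelle \cite{GLPS} wrote down scale-invariant metrics of special holonomy on $(0,\infty)\times N$, where $N$ is a nilpotent Lie group. They interpreted them as domain walls and related them to Einstein solvmanifolds. Chiossi and Fino \cite{ChF} classified the conformally parallel $G_2$ structures on rank-one solvable extensions of $N$, for derivations with a unitary eigenbasis, and found six. Agricola, Chiossi and Fino \cite{ACF} then showed that one of the six Ricci-flat metrics also has parallel spinors for connections with skew-symmetric torsion. All these metrics are singular at one end and complete at the other. They were found by imposing a large symmetry group, and it is natural to ask whether they have a meaning without it.\smallbreak

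\textbf{Question.} {\it Which geometries occur at infinity on a Ricci-flat manifold whose asymptotic cone is a half-line? In the $G_2$ case, are the six solvmanifolds the only alternatives to a cylinder?}\smallbreak

For hyperk\"ahler $4$-manifolds with square-integrable curvature the answer is part of the classification of Sun and Zhang \cite{SZ}. Such an end is either a cylinder (type ALH), or it is asymptotic to the domain wall of the Heisenberg group (type ALH$^*$). The latter has volume growth of order $4/3$ and occurs in \cite{TY,Hein,HSVZ}. Collapsed Ricci-flat $4$-manifolds are studied further in \cite{Lott,GI}, and no novelty is claimed here in dimension four.

We answer the Question in every dimension, under quadratic curvature decay. Throughout, $(M,g)$ is a connected, complete, non-compact Riemannian manifold of dimension $n\geq3$, possibly with compact boundary, and $r$ is the distance from a fixed point. We assume
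\begin{equation}\label{hyp}
\Ric=0,\qquad |\Rm|=O(r^{-2}),\qquad \diam\{r=R\}=o(R).
\end{equation}
The diameter is measured in $M$, so the last condition says that the asymptotic cone is a half-line. For a nilpotent Lie algebra $\n$ put
\begin{equation}\label{defP}
P(\n)=\sup_h\frac{\Scal(h)^2}{|\Ric(h)|^2},
\end{equation}
where $h$ runs over the left-invariant metrics, and put $P(\n)=0$ if $\n$ is abelian. A \emph{blow-down} of $M$ is a smooth pointed limit of the universal cover of the end, with metrics $R_i^{-2}g$ and base points at distance $R_i\to\infty$.

\begin{thm*}
Under \eqref{hyp}, the end of $M$ is diffeomorphic to $\Sigma\times[0,\infty)$, where $\Sigma$ is an infranilmanifold whose Lie algebra $\n$ satisfies $P(\n)\leq1$. One of the following holds.
\begin{enumerate}
\item[(I)] $\Vol\{r<R\}=R^{2+o(1)}$, and every blow-down is a Kasner metric.
\item[(II)] $\Vol\{r<R\}=R^{1+P(\n)+o(1)}$ with $P(\n)<1$. The blow-down is unique, depends only on $\n$, and is conformal to a solvmanifold.
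\end{enumerate}
If $M$ has a parallel spinor then \textup{(II)} holds. If in addition $n=7$, the blow-down is the flat cylinder or one of the six Ricci-flat metrics of \cite{ACF}.
\end{thm*}

The detailed statements are Theorems \ref{main} and \ref{g2}. In particular, subquadratic volume growth is dictated by the topology of the end. Only finitely many orders of growth occur in each dimension, all are rational, and none lies strictly between $1$ and $4/3$. No symmetry is assumed, and the first part needs no special holonomy.

The proof begins, like that of \cite{SZ}, with the collapsing theory of Cheeger, Fukaya and Gromov. This reduces blow-downs to a system of ordinary differential equations (Section \ref{sec:red}). In general the system cannot be integrated, and it has solutions running from one scale-invariant metric to another. The main new ingredient is that the logarithm of the ratio between the scalar curvature and the squared mean curvature of the orbits, taken in absolute value, is subharmonic. As a result the local order of volume growth is monotone (Theorem \ref{mono}).

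The link between nilpotent geometry and geometric invariant theory is due to Heber and Lauret \cite{Heber,La1,La2}, and the functional in \eqref{defP} is studied in \cite{LW}. Monotone quantities of a related kind are used for Bianchi cosmologies in \cite{WH}, and for negative Einstein metrics with symmetry in \cite{BL2,Th}.

\section{General set-up}\noindent
We put $d=n-1$. Endomorphisms carry the inner product $\la A,B\ra=\tr AB^t$.

\subsection{Round-up on nilsolitons}
A metric nilpotent Lie algebra with an orthonormal basis is the same as a nilpotent bracket $\mu=(\mu_{ij}^k)$ on $\R^d$. Let $|\mu|^2=\sum_{i,j,k}(\mu_{ij}^k)^2$. A symmetric matrix $A$ acts on brackets by the self-adjoint operator
\[
(A\cdot\mu)(X,Y)=A\mu(X,Y)-\mu(AX,Y)-\mu(X,AY).
\]
If $A$ is diagonal with entries $a_i$, this multiplies $\mu_{ij}^k$ by $a_k-a_i-a_j$. The Ricci endomorphism and the scalar curvature are given by \cite{La2}
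\begin{equation}\label{ric}
\la\Ric_\mu,A\ra=\tfrac14\la A\cdot\mu,\mu\ra,\qquad S:=-\Scal_\mu=\tfrac14|\mu|^2 .
\end{equation}
For $\mu\neq0$ put $m=m(\mu)=\Ric_\mu/S$. Then $\la m,A\ra$ is a weighted average of the numbers $a_k-a_i-a_j$, $i\ne j$, where the $a_i$ are the eigenvalues of $A$. Hence
\[
\tr m=-1,\qquad |m|\leq\sqrt3,\qquad P(\n)=\sup_h|m(h)|^{-2}.
\]

A \emph{nilsoliton} is a non-zero bracket for which $\Ric_\mu$ is the sum of a multiple of the identity and a derivation. We shall use the real form of the Kirwan--Ness theorem \cite{Ness,La2,BL1}.
\begin{quote}
(KN) Let $\n$ be non-abelian, with bracket $\mu$. The infimum of $|m|$ on $\GL(d,\R)\cdot\mu$ is attained on $\overline{\GL(d,\R)\cdot\mu}\setminus\{0\}$. The minimisers are nilsolitons and form a single orbit under scalings and $\mathrm O(d)$. If $\n$ itself has a nilsoliton metric, that metric is a minimiser.
\end{quote}
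We call this orbit the nilsoliton \emph{attached} to $\n$.

Give the space of inner products on $\n$ the symmetric metric in which a curve $h$ has speed $|\frac12h^{-1}\dot h|$. The next lemma is the usual convexity of the Kempf--Ness function.

\begin{lem}\label{convex}
For any two inner products $h,h'$ on a non-abelian $\n$ with bracket $\mu$,
\[
\log|\mu|_{h'}\ \geq\ \log|\mu|_h-|m(h)|\,\dist(h,h').
\]
\end{lem}
\begin{proof}
The geodesic from $h$ to $h'$ is $h(e^{sA}\cdot,e^{sA}\cdot)$, $0\le s\le1$, with $A$ symmetric and $|A|=\dist(h,h')$. Along it $|\mu|^2=\sum e^{2s(a_k-a_i-a_j)}(\mu_{ij}^k)^2$. So $\log|\mu|$ is convex in $s$, and its derivative at $s=0$ is $\la m(h),A\ra$.
\end{proof}

\subsection{Invariant Ricci-flat metrics}
Let $N$ be a simply connected nilpotent group. An \emph{invariant metric} on $I\times N$, with $I$ an interval, has the form $dt^2+h(t)$ with $h(t)$ left-invariant. Let $L=\frac12h^{-1}\dot h$ be the shape operator of the orbits and $H=\tr L$ their mean curvature. Choose a left-invariant orthonormal frame $e_1,\dots,e_d$ that is parallel along the $t$-lines. In this frame the bracket becomes a curve $\mu(t)$ and $L$ a curve of symmetric matrices. If the metric is Ricci-flat, the Gauss and Riccati equations give
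\begin{equation}\label{ode}
\dot\mu=L\cdot\mu,\qquad \dot L=\Ric_\mu-HL,\qquad \dot H=-|L|^2 .
\end{equation}
The first equation holds for every invariant metric, and shows that $\mu$ vanishes everywhere or nowhere. Let $v>0$ be the volume density of the orbits, so that $\dot v=Hv$. The trace of the second equation yields
\begin{equation}\label{constraint}
|L|^2=H^2+S,\qquad \ddot v=-Sv .
\end{equation}

\subsection{Self-similar solutions}
A solution of \eqref{ode} is \emph{self-similar} if $L=D/t$ and $\mu=\mu_1/t$ with $D$, $\mu_1$ constant. The equations become
\begin{equation}\label{ss}
D\cdot\mu_1=-\mu_1,\qquad \Ric_{\mu_1}=(\kappa-1)D,\qquad |D|^2=\tr D=:\kappa .
\end{equation}
The first says that $\mathrm{Id}-D$ is a derivation. If $p=(p_1,\dots,p_d)$ lists the eigenvalues of $D$, the metric is
\[
dt^2+\sum_i t^{2p_i}(e^i)^2
\]
for a fixed left-invariant coframe $e^i$, and $v=t^\kappa$. After division by $t^2$ it is a left-invariant metric on the solvable extension of $N$ by $\mathrm{Id}-D$. Since $S=\kappa(1-\kappa)$ at $t=1$, there are three cases.
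\begin{itemize}
\item The flat \emph{cylinder}: $\mu_1=0$, $D=0$ and $\kappa=0$.
\item The \emph{Kasner metrics}: $\mu_1=0$ and $\sum p_i=\sum p_i^2=\kappa=1$.
\item The \emph{walls}: $\mu_1$ is a nilsoliton and $0<\kappa<1$. Here $m(\mu_1)=-D/\kappa$, so $\kappa=|m(\mu_1)|^{-2}$.
\end{itemize}
A wall is determined by its nilsoliton. Conversely, take a nilsoliton with $|m|>1$, put $\kappa=|m|^{-2}$ and $D=-\kappa m$, and scale the bracket so that $S=\kappa(1-\kappa)$. By \eqref{ric}, $\Ric_\mu$ is orthogonal to symmetric derivations, and \eqref{ss} follows. The resulting metric is Ricci-flat: its mixed Ricci components are given by the divergence of $L$, which vanishes because $L$ is a multiple of the Ricci tensor of a homogeneous metric.

\begin{lem}\label{finite}
In each dimension $\kappa$ takes finitely many values on self-similar solutions. They are rational, and $\kappa\geq1/3$ unless $\kappa=0$.
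\end{lem}
\begin{proof}
It suffices to consider walls. Diagonalise $D$ and let $\varepsilon_i$ be the standard basis of $\R^d$. Call $\alpha=\varepsilon_i+\varepsilon_j-\varepsilon_k$ a \emph{weight} if $(\mu_1)_{ij}^k\neq0$. The first equation in \eqref{ss} says that $\la\alpha,p\ra=1$ for every weight. By \eqref{ric}, $p/\kappa$ is a convex combination of weights. It is therefore the point of their affine span closest to the origin. There are finitely many such points, all rational, and $|p/\kappa|^2=1/\kappa$. Finally $\kappa=|m|^{-2}\geq1/3$.
\end{proof}

\section{Reduction theorem for collapsed ends}\label{sec:red}\noindent
Assume \eqref{hyp} and put $R_j=2^j$. The manifolds $(M,R_j^{-2}g)$ converge to $[0,\infty)$ in the pointed Gromov--Hausdorff sense, with $r/R_j$ as approximating map. Since $g$ is Ricci-flat, elliptic estimates give $|\nabla^k\Rm|=O(r^{-2-k})$ for all $k$.

We can therefore apply Fukaya's fibration theorem \cite{Fu} and the invariant metrics of Cheeger, Fukaya and Gromov \cite{CFG}; see \cite[\S3]{SZ} for their local form. After a diagonal argument they provide the following data for large $j$: open intervals $I_j$ exhausting $(0,\infty)$, open sets $U_j\subset M$ leaving every compact set, fibre bundles $f_j\colon U_j\to I_j$, and metrics $g_j$ on $U_j$. These have the properties below, where limits are uniform over compact subsets of $(0,\infty)$.
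\begin{enumerate}
\item[(i)] For fixed $0<a<b$ and large $j$, the set $U_j$ contains $\{aR_j\le r\le bR_j\}$. Moreover $f_j-r/R_j\to0$, and $g_j-R_j^{-2}g\to0$ with all derivatives.
\item[(ii)] The fibres of $f_j$ are infranilmanifolds whose intrinsic diameter tends to $0$.
\item[(iii)] The universal cover of $(U_j,g_j)$ is $I_j\times N_j$ with an invariant metric, and $t=f_j$. The deck group meets the group $N_j$ of left translations in a lattice, whose index is bounded in terms of $n$.
\end{enumerate}

\begin{redthm}\label{red}
Let $(M,g)$ satisfy \eqref{hyp}.
\begin{itemize}
\item[(A)] $M$ has one end $E\cong\Sigma\times[0,\infty)$, with $\Sigma$ an infranilmanifold. Denote its Lie algebra by $\n$.
\item[(B)] Every sequence $\rho_i\to\infty$ has a subsequence along which the universal covers $(\widetilde E,\rho_i^{-2}g)$ converge, smoothly on compact sets, to an invariant Ricci-flat metric on $(0,\infty)\times N_\infty$. Its brackets $\mu(t)$ are limits of brackets isomorphic to $\n$. Locally uniformly in $0<a<b$,
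\begin{equation}\label{vol}
\frac{\Vol\{a\rho_i<r<b\rho_i\}}{\Vol\{\rho_i<r<2\rho_i\}}\ \longrightarrow\ \frac{\int_a^bv\,dt}{\int_1^2v\,dt}.
\end{equation}
\item[(C)] If $M$ has a non-zero parallel spinor, every such limit has a non-zero parallel spinor with constant components in the frame $e_1,\dots,e_d,\partial_t$.
\end{itemize}
\end{redthm}

\begin{proof}
Let $(\mu_j,L_j)$ describe the invariant metric in (iii). The Riccati equation expresses $\dot L_j+L_j^2$ through the curvature of $g_j$, which is bounded over compact intervals. A solution with a very large eigenvalue blows up in a short forward or backward time. So $L_j$ is bounded on compact intervals, uniformly in $j$, and so are its derivatives. The pair $(\mu_j,L_j)$ satisfies the first equation in \eqref{ode} exactly and the other two up to $o(1)$. Hence $\frac14|\mu_j|^2=|L_j|^2-H_j^2+o(1)$ is bounded too.\smallbreak

(A) Put $F_j=R_jf_j$. Where $r$ is comparable to $R_j$ we have $|dF_j|=1+o(1)$ and $F_{j+1}-F_j=o(R_j)$, and both functions have Hessian $O(1/R_j)$. Interpolation gives $|dF_{j+1}-dF_j|=o(1)$. Let $\chi$ be a cut-off function equal to $0$ below $5/4$ and to $1$ above $7/4$. Between the hypersurfaces $\{f_j=1\}$ and $\{f_{j+1}=1\}$ set
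\[
F=F_j+\chi(f_j)(F_{j+1}-F_j).
\]
This defines a proper submersion outside a compact set, and each $\{f_j=1\}$ is one of its fibres. Assertion (A) follows.

It also follows that $U_j\subset E$ induces an isomorphism of fundamental groups. So the universal cover of $U_j$ is its preimage in $\widetilde E$, and all the deck groups equal $\Gamma=\pi_1(E)$. Let $\Lambda$ be the intersection of all subgroups of $\Gamma$ whose index is at most the bound in (iii). It has finite index, because $\Gamma$ is finitely generated, and it is a lattice in every $N_j$. By Malcev rigidity, each $N_j$ is thereby identified with the Malcev completion $N$ of $\Lambda$, whose Lie algebra is $\n$. By (ii), the orbits of $\Lambda$ are $o(1)$-dense in the orbits of $N$ for the metric $g_j$.\smallbreak

(B) Write $\rho_i=\lambda_iR_{j_i}$ with $\lambda_i\in[1,2]$. Passing to a subsequence and rescaling the limit, we reduce to $\rho_i=R_{j_i}$. By the bounds above, a subsequence of $(\mu_j,L_j)$ converges to a solution of \eqref{ode} on all of $(0,\infty)$. The limit bracket is nilpotent, since this is a closed condition. In exponential coordinates on $N$, the metric $g_j$ and the group law depend smoothly on these data. So they converge, and by (i) the metrics $R_j^{-2}g$ have the same limit. The volume $v_j(t)$ of the fibre $f_j^{-1}(t)$ satisfies $\dot v_j=H_jv_j$. Together with (i) this gives \eqref{vol}.\smallbreak

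(C) Orthonormalise the invariant frame of $g_j$ with respect to $R_j^{-2}g$. The new frame is $\Lambda$-invariant, so the components of a unit parallel spinor in it are $\Lambda$-invariant up to sign. A subsequence converges to a unit parallel spinor on the limit. Every element of $N_\infty$ is a limit of elements of $\Lambda$, by density. So the limit components are $N_\infty$-invariant up to sign, and hence constant on the connected orbits. They are constant in $t$ because the frame is parallel along the $t$-lines.
\end{proof}

A single blow-down sees only a degeneration of $\n$. To recover $\n$ we need to compare consecutive scales. Fix a large $j_0$ and a point $x_{j_0}\in\widetilde E$ with $f_{j_0}=1$. Given $x_j$, let $x_{j+1}$ be the point with $f_j=2$ on the $t$-line of $g_j$ through $x_j$. Then $t_j:=f_j(x_j)\to1$ by (i). The action of $N$ on the cover of $U_j$ associates a Killing field $\xi^*$ of $g_j$ to each $\xi\in\n$. Define inner products on $\n$ by
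\[
h_j(\xi,\xi)=R_j^2\,g_j(\xi^*,\xi^*)\big|_{x_j},\qquad h_j^+(\xi,\xi)=R_j^2\,g_j(\xi^*,\xi^*)\big|_{x_{j+1}}.
\]

\begin{lem}\label{track}
The bracket of $\n$ has norm $O(2^{-j})$ with respect to $h_j$, and
\[
\dist(h_j,h_{j+1})\leq\int_1^2|L_j|\,dt+o(1).
\]
\end{lem}
\begin{proof}
The norm of the bracket is $|\mu_j(t_j)|/R_j$, and $\dist(h_j,h_j^+)\leq\int_{t_j}^2|L_j|\,dt$. It remains to show that $\dist(h_j^+,h_{j+1})\to0$. Rescale all metrics so that $R_j=1$, put $x=x_{j+1}$, and fix a small $\delta>0$.

The vectors $\log\gamma$, $\gamma\in\Lambda$, are $o(1)$-dense in the $\delta$-ball of $h_j^+$. So the convex hull of those with $h_j^+$-norm at most $\delta$ contains the ball of radius $\delta-o(1)$. Each such $\gamma$ moves $x$ by at most $\delta$ for $g_j$, as one sees along the curve $\exp(s\log\gamma)x$. By (i) it moves $x$ by at most $\delta+o(1)$ for the rescaled $g_{j+1}$.

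Use the exponential coordinates of the structure $j+1$, centred at $x$. Since $\mu_{j+1}$ and $L_{j+1}$ are bounded, on the ball of radius $2\delta$ the metric is $(1+C\delta)$-bi-Lipschitz to its value at $x$, with $C$ independent of $j$ and $\delta$. Hence $\log\gamma$ has $h_{j+1}$-norm at most $(1+C\delta)\delta+o(1)$. By convexity,
\[
|\xi|_{h_{j+1}}\leq(1+C\delta+o(1))\,|\xi|_{h_j^+}\qquad\text{for all }\xi\in\n .
\]
The same argument applies with the two structures exchanged. Now let $\delta\to0$.
\end{proof}

\section{Families of invariant solutions}\noindent
The quantity $tH=d\log v/d\log t$ is the local order of growth of the orbit volume. It is monotone on every solution that can arise as a blow-down.

\begin{thm}\label{mono}
Let $(\mu,L)$ be a solution of \eqref{ode} defined for all $t\in(0,\infty)$. Then $0\leq tH\leq1$. Either the solution is self-similar, or $\frac{d}{dt}(tH)>0$ everywhere.
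\end{thm}

\begin{proof}
By \eqref{constraint}, $v$ is positive and concave on $(0,\infty)$. Hence $0\leq t\dot v\leq v$, which is the first claim. In particular $v\leq Ct$ for $t\geq1$.

Suppose $H$ vanishes at some time. As $H\geq0$ and $\dot H\leq0$, it vanishes from then on. So do $L$ and $\mu$, by \eqref{ode} and \eqref{constraint}, and by uniqueness the solution is the cylinder. From now on $H>0$, and we put
\[
q^2=\frac{|L|^2}{H^2}=1+\frac{S}{H^2}.
\]

\noindent\textbf{Step 1: $q\leq\sqrt3$.}
We have $\frac{d}{dt}(vL)=v\Ric_\mu$, whose norm is at most $\sqrt3\,vS=-\sqrt3\,\ddot v$. So $|vL|-\sqrt3\,\dot v$ is non-decreasing. Suppose it equals $c>0$ at some time. From then on $|vL|\geq c+\dot v$, so
\[
v^2S=|vL|^2-\dot v^2\geq c^2 .
\]
Thus $\ddot v\leq-c^2/v\leq-c^2/(Ct)$ for large $t$. This forces $\dot v\to-\infty$, a contradiction.\medbreak

\noindent\textbf{Step 2: $q$ is non-increasing.}
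If $\mu=0$ then $q=1$. Otherwise put
\[
u=\tfrac12\log\frac{S}{H^2},\qquad a=\la m,L\ra=\frac{\la L\cdot\mu,\mu\ra}{|\mu|^2},\qquad b=\frac{|L|^2}{H}=H+\frac SH .
\]
By \eqref{ode} we have $\dot S=2aS$ and $\dot u=a+b$. Differentiating $a$, and using that $L$ acts on brackets as a self-adjoint operator, we get
\[
\dot a=\la m,\dot L\ra+2\,\frac{|L\cdot\mu|^2}{|\mu|^2}-2a^2
=S|m|^2-Ha+2\,\frac{|L\cdot\mu-a\mu|^2}{|\mu|^2}.
\]
Differentiating $b$, we get
\[
\dot b=-|L|^2+\frac{2aS}{H}+\frac{S|L|^2}{H^2}
=-Hb+S\Big(2\Big\la m,\frac LH\Big\ra+\Big|\frac LH\Big|^2\Big).
\]
The sum of these two identities is
\begin{equation}\label{key}
\frac1v\frac{d}{dt}(v\dot u)=\ddot u+H\dot u
=S\,\Big|m+\frac LH\Big|^2+2\,\frac{|L\cdot\mu-a\mu|^2}{|\mu|^2}\ \geq\ 0 .
\end{equation}
If $\dot u$ were positive at some time, we would have $\dot u\geq c/v\geq c/(Ct)$ for large $t$, with $c>0$. Then $u$ would be unbounded above, contrary to Step 1. So $\dot u\leq0$, and $q$ is non-increasing.\medbreak

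\noindent\textbf{Step 3: conclusion.}
The last equation in \eqref{ode} reads $\frac{d}{dt}(1/H)=q^2$. Since $1/H>0$ on $(0,t)$, Step 2 gives
\begin{equation}\label{harnack}
\frac1{H(t)}\ \geq\ \int_0^tq^2\ \geq\ t\,q(t)^2 .
\end{equation}
Therefore $\frac{d}{dt}(tH)=H(1-tHq^2)\geq0$.

Suppose this derivative vanishes at $t_0$. Then both inequalities in \eqref{harnack} are equalities at $t_0$. So on $(0,t_0]$ the function $q$ is constant and $H=\kappa/t$, where $\kappa=q^{-2}$.

If $\mu=0$, then $\kappa=1$ and $\dot L=-L/t$. If $\mu\neq0$, then $u$ is constant on $(0,t_0]$, so \eqref{key} gives $m=-L/H$ and $L\cdot\mu=a\mu$. In that case
\[
a=-\frac{|L|^2}{H}=-\frac1t,\qquad \dot L=-\Big(\frac SH+H\Big)L=-\frac Lt,\qquad \dot\mu=-\frac\mu t .
\]
In both cases the solution is self-similar on $(0,t_0]$, and by uniqueness it is self-similar everywhere.
\end{proof}

\section{Volume growth and topology}\noindent
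We can now prove the first part of the theorem in the Introduction.

\begin{thm}\label{main}
Let $(M,g)$ satisfy \eqref{hyp}, and let $\n$ be the Lie algebra of its end. Then all blow-downs of $M$ are self-similar with the same value of $\kappa$, and
\[
\lim_{R\to\infty}\frac{\Vol\{r<2R\}}{\Vol\{r<R\}}=2^{1+\kappa},\qquad P(\n)\leq\kappa\leq1 .
\]
Exactly one of the following holds.
\begin{itemize}
\item[a)] $\kappa=1$, and every blow-down is a Kasner metric.
\item[b)] $\kappa=0$, the algebra $\n$ is abelian, and every blow-down is the cylinder.
\item[c)] $1/3\leq\kappa=P(\n)<1$, and every blow-down is the wall of the nilsoliton attached to $\n$.
\end{itemize}
\end{thm}

\begin{proof}
\textbf{Blow-downs are self-similar.} Consider the continuous function
\[
\Phi(R)=\frac{\Vol\{2R<r<4R\}}{\Vol\{R<r<2R\}} .
\]
Along a blow-down sequence $\rho_i$, formula \eqref{vol} shows that $\Phi(\lambda\rho_i)$ converges, locally uniformly in $\lambda>0$, to
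\[
\Phi_\infty(\lambda)=\frac{2\int_\lambda^{2\lambda}v(2t)\,dt}{\int_\lambda^{2\lambda}v(t)\,dt}.
\]
Since every sequence has such a subsequence, $\Phi$ is bounded for large $R$. If the blow-down is self-similar, then $\Phi_\infty\equiv2^{1+\kappa}$. If it is not, Theorem \ref{mono} shows that $v(2t)/v(t)$ is strictly increasing. The average of this function over $[\lambda,2\lambda]$ with weight $v\,dt$ is $\Phi_\infty(\lambda)/2$, so $\Phi_\infty$ is strictly increasing as well.

Suppose that $\liminf\Phi<\limsup\Phi$. By Lemma \ref{finite} we can choose $c<c'$ strictly between these limits so that $c'$ is none of the finitely many values $2^{1+\kappa}$. There are then $\rho_i<\rho_i'$ tending to infinity with
\[
\Phi(\rho_i)=c',\qquad \Phi(\rho_i')=c,\qquad \Phi\leq c'\ \text{ on }[\rho_i,\rho_i'].
\]
Pass to a blow-down along $\rho_i$. It has $\Phi_\infty(1)=c'$, so it is not self-similar and $\Phi_\infty$ is strictly increasing. If a subsequence of $\rho_i'/\rho_i$ converges to some $\lambda\geq1$, then $\Phi_\infty(\lambda)=c<c'$. Otherwise $\Phi_\infty(2)\leq c'$. Both are impossible.

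Hence $\Phi(R)$ has a limit. Every blow-down then has constant $\Phi_\infty$, so it is self-similar, and $2^{1+\kappa}=\lim\Phi$. As this limit is at least $2$, summing over dyadic annuli gives the stated limit for balls. In particular $\Vol\{r<R\}=R^{1+\kappa+o(1)}$.\medbreak

\noindent\textbf{The inequality $P(\n)\leq\kappa$.} We may assume that $\n$ is non-abelian. Every blow-down has $|L|=\sqrt\kappa/t$, so $\int_1^2|L_j|\,dt\to\sqrt\kappa\log2$. By Lemma \ref{track}, for any fixed inner product $h$ on $\n$,
\[
\dist(h,h_j)\leq j\sqrt\kappa\log2+o(j),\qquad \log|\mu|_{h_j}\leq-j\log2+O(1).
\]
Insert these in Lemma \ref{convex}, divide by $j$ and let $j\to\infty$. The result is
\[
|m(h)|\sqrt\kappa\geq1\qquad\text{for every }h .
\]
So $\kappa>0$ and $P(\n)\leq\kappa$. In particular $\kappa=0$ forces $\n$ to be abelian, which settles b). Case a) is immediate.\medbreak

\noindent\textbf{The case $0<\kappa<1$.} Every blow-down is a wall. Its bracket $\mu_1\neq0$ is a limit of brackets isomorphic to $\n$, and $|m(\mu_1)|^{-2}=\kappa$. By continuity $P(\n)\geq\kappa$, so $P(\n)=\kappa$. Thus $\mu_1$ minimises $|m|$ on the orbit closure of $\n$. By (KN) it is the nilsoliton attached to $\n$, and this determines the wall. The bound $\kappa\geq1/3$ comes from Lemma \ref{finite}.
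\end{proof}

\begin{NB}\label{sharp}
The theorem is sharp as a statement about ends. Take a wall whose group has a lattice $\Lambda$. Since $p_i^2\leq\kappa<1$, the manifold $[1,\infty)\times\Lambda\backslash N$ satisfies \eqref{hyp}. The same is true of torus quotients of the cylinder and of the non-flat Kasner metrics.

The inequality $P(\n)\le1$ is a genuine topological obstruction. The product metric on $k$ copies of the three-dimensional Heisenberg group has $\Scal^2/|\Ric|^2=k/3$. So the cross-section of an end satisfying \eqref{hyp} is never a product of four Heisenberg nilmanifolds.
\end{NB}

\section{The six examples}\noindent
The Ricci-flat metrics of \cite{ACF} are self-similar, so they are the walls of their Lie algebras. They are listed in Table \ref{tab}, with the numbering of that paper. The entries of each algebra are the differentials of a basis of $1$-forms. The exponents are $p_i=1-C_i$, where the $C_i$ are the eigenvalues in \cite[Table 1]{ACF} with the conformal constant set to $1$.

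\begin{table}[ht]
\renewcommand{\arraystretch}{1.35}
\begin{tabular}{|c|c|c|c|}\hline
Example & $\n$ & exponents $p$ & $1+\kappa$\\ \hline\hline
(1) & $(0,0,e_{15},0,0,0)$ & $\frac13(1,0,-1,0,1,0)$ & $4/3$\\ \hline
(2) & $(0,0,e_{15},e_{25},0,e_{12})$ & $\frac15(2,2,-1,-1,2,-1)$ & $8/5$\\ \hline
(3) & $(0,0,e_{15}-e_{46},0,0,0)$ & $\frac14(1,0,-2,1,1,1)$ & $3/2$\\ \hline
(4) & $(0,e_{45},-e_{15}-e_{46},0,0,0)$ & $\frac15(1,-1,-2,2,2,1)$ & $8/5$\\ \hline
(5) & $(0,e_{45},e_{46},0,0,0)$ & $\frac14(0,-1,-1,2,1,1)$ & $3/2$\\ \hline
(6) & $(0,e_{16}+e_{45},e_{15}-e_{46},0,0,0)$ & $\frac13(1,-1,-1,1,1,1)$ & $5/3$\\ \hline
\end{tabular}
\medskip
\caption{The $G_2$ walls and their orders of volume growth.}\label{tab}
\end{table}

We cannot simply quote the classification of \cite{ChF}, because a blow-down does not come with a unitary eigenbasis. The proof below does without one.

\begin{thm}\label{g2}
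Let $(M,g)$ satisfy \eqref{hyp} and have a non-zero parallel spinor.
\begin{itemize}
\item[a)] In every dimension $\kappa=P(\n)<1$, and the blow-down is unique.
\item[b)] If $n=7$, then either $\n$ is abelian and the blow-down is the cylinder, or $\n$ is one of the algebras \textup{(1)--(6)} and the blow-down is the corresponding wall. Each of these seven possibilities occurs on a manifold with compact boundary.
\end{itemize}
\end{thm}

\begin{proof}
Consider a blow-down at $t=1$ and write $\mu=\mu_1$. For $X$ tangent to $N_\infty$, the Levi-Civita connection form is the $2$-form
\[
A_X=\gamma_X+dt\wedge DX,\qquad \gamma_X(Y,Z)=\la\nabla^{N_\infty}_XY,Z\ra .
\]
By Reduction Theorem \ref{red}(C), all the $A_X$ annihilate a fixed non-zero spinor.\smallbreak

a) If $\mu=0$, then $A_X=dt\wedge DX$. This acts invertibly on spinors unless $DX=0$, so $D=0$. Kasner metrics are thus excluded, and Theorem \ref{main} gives the claim.\smallbreak

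b) Assume that the blow-down is a wall. We show that it appears in Table \ref{tab}.\medbreak

\noindent\textbf{Step 1: $\kappa\leq2/3$.}
We may take the spinor to be real. It defines a $G_2$ form $\varphi=dt\wedge\omega+\eta^+$, where $(\omega,\eta^+)$ is an $\mathrm{SU}(3)$ structure with $\omega=\la J\cdot,\cdot\ra$. The condition $A_X\in\mathfrak g_2$ means that $A_X$ is orthogonal to all the forms $Z\hook\varphi$. For $Z$ tangent to $N_\infty$ it reads
\[
\la\gamma_X,Z\hook\eta^+\ra=\la JZ,DX\ra .
\]
Let $\eta=\eta^+(J^{-1}\cdot,\cdot,\cdot)$, which is $\pm\eta^-$. This $3$-form has $|\eta|^2=4$, and for each unit vector $X$ the $2$-form $X\hook\eta$ has rank $4$ and squared norm $2$. Take $Z=J^{-1}X$ and sum over an orthonormal basis. This gives $\kappa=\la\sum_ie^i\wedge\gamma_{e_i},\eta\ra$. By the Koszul formula, $\sum_i e^i\wedge\gamma_{e_i}=\frac12c$, where $c(X,Y,Z)$ is the cyclic sum of $\la\mu(X,Y),Z\ra$. Hence
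\begin{equation}\label{calib}
2\kappa=\la c,\eta\ra\leq2|c| .
\end{equation}

Work in an orthonormal eigenbasis of $D$. The numbers $C_i=1-p_i$ are positive, and $\mu_{ij}^k\neq0$ implies $C_k=C_i+C_j$. So in that case $i,j,k$ are distinct, and at most one of $\mu_{ij}^k,\mu_{jk}^i,\mu_{ki}^j$ is non-zero. It follows that
\[
|c|^2=\tfrac12|\mu|^2=2\kappa(1-\kappa).
\]
Now \eqref{calib} gives $\kappa\leq2/3$, and equality forces $c=\eta/3$.\medbreak

\noindent\textbf{Step 2: $\mu$ is two-step nilpotent.}
Suppose not. Then there are indices with $\mu_{ij}^k\neq0$ and $\mu_{ks}^l\neq0$. The corresponding weights are $\alpha=\varepsilon_i+\varepsilon_j-\varepsilon_k$ and $\alpha'=\varepsilon_k+\varepsilon_s-\varepsilon_l$. Since $C_l>C_k>C_i,C_j$ and $s\neq k$, we have $\la\alpha,\alpha'\ra\leq0$. Therefore
\[
2=\la\alpha+\alpha',p\ra\leq\sqrt6\,|p|,\qquad\text{that is,}\qquad \kappa\geq2/3 .
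\]
By Step 1, $\kappa=2/3$ and $c=\eta/3$. For any index $w$ put
\[
a_w=\sum_{x<y}(\mu_{xy}^w)^2,\qquad b_w=\sum_{x,y}(\mu_{wx}^y)^2 .
\]
Then $a_w+b_w=|e_w\hook c|^2=2/9$. On the other hand, \eqref{ric} and \eqref{ss} give
\[
\tfrac12(a_w-b_w)=\Ric_\mu(e_w,e_w)=-\tfrac13p_w .
\]
So $|p_w|\leq1/3$ for all $w$. The equation $\la\alpha,p\ra=1$ now forces $p_k=-1/3$, while $\la\alpha',p\ra=1$ forces $p_k=1/3$. This is a contradiction.\medbreak

\noindent\textbf{Step 3: identification.}
There are seven non-abelian two-step nilpotent real Lie algebras of dimension six (see the list in \cite{Sal}). They are (1)--(6) and the sum of two Heisenberg algebras. The nilsoliton on the last one is the product of two equal metrics. It has $\kappa=2/3$, and $c$ is a multiple of $e^{123}+e^{456}$. Then $e_1\hook c$ has rank $2$, which contradicts $c=\eta/3$. So $\mu$ is one of (1)--(6). By (KN) each of these algebras has only one wall, namely the one in Table \ref{tab}.

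Every six-dimensional nilpotent Lie algebra that is not abelian has a nilsoliton metric \cite{Will}. By (KN), the nilsoliton attached to $\n$ is therefore isomorphic to $\n$. So $\n$ itself is the algebra in the table.

Finally, the six algebras have rational structure constants, so their groups have lattices. Their walls carry invariant torsion-free $G_2$ structures \cite{ChF,ACF}. The quotients in Remark \ref{sharp}, together with $[1,\infty)\times T^6$, realise all seven cases.
\end{proof}

\begin{NB}
Example (2), on which the torsion connections of \cite{ACF} live, now has an intrinsic description. It is the geometry at infinity of every $G_2$ manifold that satisfies \eqref{hyp} and whose end is modelled on the free two-step nilpotent algebra with three generators.
\end{NB}

\noindent Three matters are not settled here. The convergence to the model is proved without a rate. We do not decide which walls occur on complete manifolds without boundary; the cylinder and example (1) do, as products of ALH and ALH$^*$ spaces with a flat $T^3$. Nor do we know whether the diameter condition in \eqref{hyp} follows from the other two when the volume growth is subquadratic.

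\end{document}
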